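\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{The sharp estimate in the $H^2$-Corona problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the estimate $C\delta^{-1-q}|\log\delta|$, $q=\min\{n,m-1\}$, in the $H^2$-Corona theorem is optimal for every dimension $n$ and every number $m\ge2$ of generators. On the unit disc we compute the corona constant exactly. It is asymptotic to $2e\,\delta^{-2}|\log\delta|$. For two generators we prove the optimal estimate on all bounded pseudoconvex domains with Lipschitz boundary.

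\bigskip
\noindent{\sc Mathematics Subject Classification} (2020): 32A35, 30H80, 32W05, 32U05.

\smallskip
\noindent{\sc Keywords}: Hardy space, Corona problem, analytic disc, $\dbar$-operator, Lipschitz domain.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded domain with Lipschitz boundary, and let $H^2(\Omega)$ be its Hardy space, normed by the $L^2$ norm of the boundary values. Vectors carry the Euclidean norm, and $g\cdot h=\sum g_jh_j$. We study the quantitative form of the Corona problem.

\begin{problem}
Let $m\ge2$ and $0<\delta<1$. Find the least constant $C_{\Omega,m}(\delta)\le\infty$ such that, for every holomorphic $g:\Omega\to\C^m$ with $\delta\le|g|\le1$ and every $f\in H^2(\Omega)$, there is $h\in H^2(\Omega)^m$ with
$$
g\cdot h=f,\qquad \|h\|_{H^2}\le C_{\Omega,m}(\delta)\|f\|_{H^2}.
$$
\end{problem}

This constant is nonincreasing in $\delta$ and nondecreasing in $m$. On the unit disc $\D$ it is also the best bound for bounded solutions of $g\cdot h=1$, so it is finite by Carleson's theorem \cite{Carleson}. The known estimates for small $\delta$ are
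\begin{equation}\label{eq:gap}
c\,\delta^{-2}\log|\log\delta|\le C_{\D,m}(\delta)\le C\delta^{-2}|\log\delta|.
\end{equation}
The lower bound is due to Treil \cite{Treil}, who refined Tolokonnikov's bound $c\delta^{-2}$ \cite{Tol}. The upper bound is due to Uchiyama \cite{Uchiyama}. Treil and Wick \cite{TW} obtained it with leading coefficient about $16.8$.

In several variables bounded solutions need not exist. This was shown for some smooth pseudoconvex domains by Sibony \cite{Sibony} and Forn{\ae}ss--Sibony \cite{FS}. A recent preprint of Pan, Wang and Yu \cite{PWY} gives counterexamples on the ball and the polydisc. For $H^2$ the answer is positive. The next theorem was proved by Andersson \cite{And1,And2} for domains with a plurisubharmonic (psh) defining function, by Chen and Xing \cite{CX} for delta-regular domains, and by Xing \cite{Xing} in general. The last paper also treats $H^p$ for $p<2$.

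\begin{theorem}[cf. \cite{And1,And2,CX,Xing}]\label{th:known}
If $\Omega\subset\C^n$ is bounded and pseudoconvex with $C^2$ boundary, then $C_{\Omega,m}(\delta)\le C_\Omega\,\delta^{-1-q}|\log\delta|$ for $\delta\le1/e$, where $q=\min\{n,m-1\}$.
\end{theorem}

Our main result is that neither the exponent nor the logarithm can be improved, even in Andersson's class of domains.

\begin{theorem}\label{th:main}
For every $n\ge1$ there are a bounded domain $\Omega\subset\C^n$ with a $C^\infty$ psh defining function and a constant $c>0$ such that
$$
C_{\Omega,m}(\delta)\ge c\,\delta^{-1-q}|\log\delta|\qquad\text{for all } m\ge2 \text{ and } 0<\delta\le 1/e .
$$
\end{theorem}

On the disc we close the gap in \eqref{eq:gap} with an exact formula.

\begin{theorem}\label{th:disc}
Let $0<\delta<1$, and let $\tau>1$ be the solution of $\cosh\tau+\tau^{-1}\sinh\tau=e\,\delta^{-2}$. Then for every $m\ge2$,
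$$
C_{\D,m}(\delta)=K(\delta):=\sqrt{\tau^2\cosh^2\tau-\sinh^2\tau}.
$$
This is also the best constant in Carleson's Corona theorem. As $\delta\to0$,
$$
K(\delta)=(2e+o(1))\,\delta^{-2}|\log\delta|.
$$
\end{theorem}

For two generators we weaken the regularity in Theorem \ref{th:known} from $C^2$ to Lipschitz, and we show that the estimate is sharp on every $C^2$ domain.

\begin{theorem}\label{th:two}
Let $\Omega\subset\C^n$ be a bounded domain.
\begin{enumerate}
\item If $\Omega$ is pseudoconvex with Lipschitz boundary, then $C_{\Omega,2}(\delta)\le C_\Omega\,\delta^{-2}|\log\delta|$ for $\delta\le1/e$.
\item If $\Omega$ has $C^2$ boundary, then $C_{\Omega,2}(\delta)\ge K(\delta)$ for $0<\delta<1$.
\end{enumerate}
\end{theorem}

The upper bound in Theorem \ref{th:disc} follows the idea of Berndtsson--Ransford \cite{BR} and S{\l}odkowski \cite{Slod}, who solved the Corona problem by selecting a holomorphic function from a suitable family of convex sets. The new point is that Poletsky's theorem on analytic discs reverses this argument. Any bound for the corona constant produces a psh function, and symmetry reduces that function to an ordinary differential inequality. The principle that sharp constants correspond to subharmonic minorants goes back to Cole (see \cite{Gamelin}).

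For Theorem \ref{th:main} we combine extremal data in the normal direction with elliptic functions in the tangential directions. As in \cite{Sibony,FS}, the domain is a Hartogs domain carrying a sequence of ever finer obstructions. For Theorem \ref{th:two}(1) we solve a differentiated $\dbar$-equation locally, and patch the solutions by a smoothing iteration in which Kohn's weight \cite{Kohn} absorbs the errors.

We do not settle the following questions.

\begin{problem}
Does Theorem \ref{th:known} hold on Lipschitz pseudoconvex domains when $q\ge2$? What is the order of $C_{\Omega,m}(\delta)$ on the unit ball when $q\ge2$?
\end{problem}

\section{Preliminaries}

We write $\langle\xi,g\rangle=\xi\cdot\bar g$ and $|\xi\wedge g|^2=|\xi|^2|g|^2-|\langle\xi,g\rangle|^2$. Integrals over the unit circle $\T$ are normalized. Implicit constants never depend on $\delta$, $g$ or $f$. We put
$$
X_\delta=\{x\in\C^2:\delta<|x|<1\}.
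$$

\subsection{Analytic discs}
A \emph{disc} in a domain $Y$ is a holomorphic map from a neighborhood of $\overline\D$ into $Y$.

\begin{theorem}[Poletsky \cite{Pol}; see also \cite{BS}]\label{th:Pol}
Let $\Phi$ be an upper semicontinuous function on an arbitrary domain $Y\subset\C^N$. Then its envelope
$y\mapsto\inf\{\int_\T\Phi\circ\phi:\ \phi\text{ a disc in }Y,\ \phi(0)=y\}$
is psh or identically $-\infty$.
\end{theorem}

\begin{theorem}[Toeplitz Corona theorem; see {\cite[Chapter 8]{AM}}]\label{th:Toep}
Let $g\in H^\infty(\D)^m$ and $M>0$. There is $h\in H^\infty(\D)^m$ with $g\cdot h=1$ and $|h|\le M$ if and only if, for each $F\in H^2(\D)$, the equation $g\cdot H=F$ has a solution with $\|H\|_{H^2}\le M\|F\|_{H^2}$.
\end{theorem}

By weak compactness it suffices here to consider polynomials $F$.

\begin{lemma}\label{lm:env}
Let $\gamma:X_\delta\to\C^2\setminus\{0\}$ be holomorphic. Suppose that for every disc $x$ in $X_\delta$ there is $h\in H^\infty(\D)^2$ with $(\gamma\circ x)\cdot h=1$ and $|h|\le M$. Let $\B$ be the envelope on $X_\delta\times\C^2$ of
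$$
\Phi(x,\xi)=\re\frac{\langle\xi,\gamma\rangle}{|\gamma|^2}+\sqrt{M^2|\gamma|^2-1}\;\frac{|\xi\wedge\gamma|}{|\gamma|^2},\qquad\gamma=\gamma(x).
$$
Then $\B$ is psh, $-M|\xi|\le\B\le\Phi$, and
\begin{equation}\label{eq:sym}
\B(x,\lambda\xi+c\gamma(x))=\lambda\B(x,\xi)+\re c\qquad(\lambda>0,\ c\in\C).
\end{equation}
\end{lemma}

\begin{proof}
Constant discs show that $M|\gamma|\ge1$ and $\B\le\Phi$. The number $\Phi(x,\xi)$ is the maximum of $\re\xi\cdot h$ over all vectors $h$ with $\gamma(x)\cdot h=1$ and $|h|\le M$. If $(x,\xi)$ is a disc and $h$ is a solution belonging to $x$, then
$$
\int_\T\Phi(x,\xi)\ge\re\int_\T\xi\cdot h=\re\xi(0)\cdot h(0)\ge-M|\xi(0)|.
$$
So $\B$ is psh by Theorem \ref{th:Pol}. The substitution $\xi\mapsto\lambda\xi+c\,\gamma\circ x$ in the discs gives \eqref{eq:sym}.
\end{proof}

\subsection{Hardy space}
Let $\Omega$ be a bounded Lipschitz domain. We denote its boundary distance by $d=d_\Omega$ and its $L^2$ Sobolev spaces by $W^s$. Set
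$$
\|u\|_*^2=\sup_{t>0}\frac1t\int_{\{d<t\}}|u|^2 .
$$
Fix a ball $B\Subset\Omega$. By results of Dahlberg \cite{D1,D2} and Jerison--Kenig \cite[\S\S4--5]{JK} (see \cite{Kenig} for the plane), harmonic functions satisfy
\begin{equation}\label{eq:norms}
\|u\|_{L^2(\partial\Omega)}^2\asymp\|u\|_{W^{1/2}}^2\asymp\int_B|u|^2+\int_\Omega d\,|\nabla u|^2\asymp\|u\|_*^2 .
\end{equation}
Here the first quantity is taken to be infinite unless the nontangential maximal function is in $L^2$. The constants depend only on $B$ and the Lipschitz character. (For the last quantity, note that it is bounded by the maximal function, and that it bounds the $L^2$ norms on the boundaries of a suitable uniformly Lipschitz exhaustion.)

If $u\in L^2$ and $\Delta u\in W^{-1}$, then $u$ is the sum of a harmonic function and a function in $W^1_0$ of norm $\lesssim\|\Delta u\|_{W^{-1}}$. Hence
\begin{equation}\label{eq:norms2}
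\|u\|_*+\|\Delta u\|_{W^{-1}}\asymp\|u\|_{W^{1/2}}+\|\Delta u\|_{W^{-1}} .
\end{equation}

\subsection{A Carleson-type inequality}
Let $\Sigma\subset\C$ be a simply connected bounded Lipschitz domain and $\psi\in C^2(\Sigma)$ a bounded subharmonic function. Then
\begin{equation}\label{eq:carl}
\int_\Sigma d_\Sigma|f|^2\Delta\psi\lesssim\osc(\psi)\,\|f\|^2_{H^2(\Sigma)}.
\end{equation}
On $\D$ this is Uchiyama's lemma (see \cite[Lemma 2.2]{CX}). In general, apply it to $(f\circ\phi)\sqrt{\phi'}$ and $\psi\circ\phi$, where $\phi$ is a Riemann map. If $\delta\le|g|\le1$ on $\Sigma$, then, as in \cite{CX},
\begin{equation}\label{eq:psi}
\psi_g:=\log(|g|^2+\delta^2)\quad\text{satisfies}\quad\osc(\psi_g)\le2|\log\delta|,\qquad\Delta\psi_g\ge\delta^2|g'|^2/|g|^4 .
\end{equation}

\section{The case of the unit disc}

Let $R$ be a real function on an interval. For $g,\xi\in\C^m$ with $s=\log|g|^2$ in that interval, set
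$$
\B_R(g,\xi)=\re\frac{\langle\xi,g\rangle}{|g|^2}+R(s)\frac{|\xi\wedge g|}{|g|^2}.
$$

\begin{lemma}\label{lm:levi}
Let $m\ge2$ and let $R$ be smooth. Then $\B_R$ is psh if and only if
\begin{equation}\label{eq:ode}
R'>R>0,\qquad R''>0,\qquad R\ge\frac{(R')^2}{R''}+\frac1{R'-R}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\B_R$ is continuous, it suffices to test its Levi form off the analytic set $\{\xi\wedge g=0\}$. Use the coordinates
$$
g=e^\zeta(1,t),\qquad\xi=cg+e^\zeta(0,w),\qquad t=(t_1,t'),\ w=(w_1,w')\in\C\times\C^{m-2}.
$$
By unitary invariance and homogeneity in $\xi$, we may work at $t=0$, $w=(1,0)$. Up to terms of third order,
$$
\B_R=\re c+\re\langle w,t\rangle+R(2\re\zeta+|t|^2)\Big(|w_1|+\tfrac12|w'|^2+\tfrac12|t'|^2-|t|^2\Big).
$$
So the Levi form in the direction $(d\zeta,dt,dw)=(Z,T,V)$ is
\begin{align*}
&R''|Z|^2+(R'-R)|T_1|^2+\tfrac14R|V_1|^2+R'\re Z\bar V_1+\re V_1\bar T_1\\
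&\qquad+(R'-\tfrac12R)|T'|^2+\tfrac12R|V'|^2+\re\langle V',T'\rangle .
\end{align*}
Minimizing over $Z$ and $T_1$ shows that the first line is nonnegative exactly when \eqref{eq:ode} holds. In that case $R(R'-R)>1$, so the second line is nonnegative too.
\end{proof}

For $\tau>1$ put
$$
\ell(\tau)=\log(\cosh\tau+\tau^{-1}\sinh\tau)-1,\qquad\rho(\tau)=\sqrt{\tau^2-1}\,\cosh\tau .
$$
Both functions increase from $0$ to $\infty$. In Theorem \ref{th:disc} we have $\ell(\tau)=\log\delta^{-2}$ and $K(\delta)^2=1+\rho(\tau)^2$.

\begin{lemma}\label{lm:ode}
There is a smooth solution of \eqref{eq:ode} on $(-\ell(\tau),0]$ with $R(0)=\rho(\tau)$. Conversely, if a smooth solution on $[s_0,s_1]$ is bounded by $\rho(\tau)$, then $s_1-s_0\le\ell(\tau)$.
\end{lemma}

\begin{proof}
Set $A=(1+(R'-R)^2)/(R')^2$. Then
$$
A'=2(R')^{-3}\big[R''\big(R(R'-R)-1\big)-(R')^2(R'-R)\big].
$$
Given the other conditions in \eqref{eq:ode}, the last one therefore says that $A'\ge0$.

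Let $0<a<1$ and $b=\sqrt{1-a^2}$. The equation $A=a^2$ says that $R'$ is a root of
$$
p_R(X)=b^2X^2-2RX+R^2+1.
$$
The roots are real exactly when $R\ge b/a$, and the larger one is $F_a(R)=b^{-2}(R+\sqrt{a^2R^2-b^2})$. The substitution $R=(b/a)\cosh\theta$ gives
$$
\int_{b/a}^{(b/a)\cosh\theta}\frac{dR}{F_a(R)}=\sigma(a,\theta):=\log(\cosh\theta+a\sinh\theta)-a\theta .
$$
The solution of $R'=F_a(R)$ that starts from the value $b/a$ satisfies \eqref{eq:ode}. With $a=1/\tau$ and $0<\theta\le\tau$ this proves the first assertion.

For the converse, note that \eqref{eq:ode} implies $R'>R+1/R$, whence $A<1$. Put $a^2=A(s_0)$. Then $R\ge R(s_0)\ge b/a$. Since $A\ge a^2$, we have $p_R(R')\ge0$, whereas
$$
p_R(R+1/R)=(1+R^{-2})(b^2-a^2R^2)\le0.
$$
Hence $R'\ge F_a(R)$. It follows that $s_1-s_0\le\sigma(a,\theta)$, where $(b/a)\cosh\theta=\rho(\tau)$. Along this curve $\theta$ increases with $a$ and $d\sigma/da=1/a-\theta$. So $\sigma$ is largest when $a\theta=1$. At that point $\theta=\tau$ and $\sigma=\ell(\tau)$.
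\end{proof}

\begin{proposition}\label{pr:lower}
Suppose that for every disc $g$ in $X_\delta$ there is $h\in H^\infty(\D)^2$ with $g\cdot h=1$ and $|h|\le M$. Then $M\ge K(\delta)$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lm:env} with $\gamma(x)=x$. The function $\Phi$, and therefore $\B$, is invariant under $(g,\xi)\mapsto(Ug,U\xi)$ for unitary $U$. Together with \eqref{eq:sym}, this shows that $\B=\B_R$ for a bounded measurable function $R$ on $(\log\delta^2,0)$. From $\B\le\Phi$ we get $R\le\sqrt{M^2-1}$.

Since $\B_R(e^{y/2}g,e^{y/2}\xi)=\B_{R(\cdot+y)}(g,\xi)$, the function $\B_R$ stays psh when $R$ is mollified. By Lemma \ref{lm:levi}, we obtain smooth solutions of \eqref{eq:ode}, bounded by $\sqrt{M^2-1}$, on intervals whose lengths tend to $\log\delta^{-2}$. Lemma \ref{lm:ode} now gives $\sqrt{M^2-1}\ge\rho(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:disc}]
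By Theorem \ref{th:Toep} and Proposition \ref{pr:lower}, it remains to solve $g\cdot h=1$ with $|h|\le K(\delta)$. By normal families and the continuity of $K$, we may assume that $g$ is holomorphic near $\overline\D$ and that $\delta<|g|<1$ there. Take $R$ from the first part of Lemma \ref{lm:ode}. Let $\mathcal K$ be the set of $h\in L^\infty(\T)^m$ with
\begin{equation}\label{eq:ball}
g\cdot h=1,\qquad\big|h-\bar g/|g|^2\big|\le R(s)/|g|\qquad\text{a.e. on }\T .
\end{equation}
This set is convex and weak-$*$ compact. If it were disjoint from $H^\infty(\D)^m$, the Hahn--Banach theorem would give $\xi\in H^1(\D)^m$ with $\xi(0)=0$ and
$$
0>\max_{h\in\mathcal K}\re\int_\T\xi\cdot h=\int_\T\B_R(g,\xi).
$$
By density we may take $\xi$ to be a polynomial. This is impossible, because $\B_R(g,\xi)$ is subharmonic and vanishes at $0$.

So some $h\in H^\infty(\D)^m$ satisfies \eqref{eq:ball}, and $|h|^2\le(1+R(s)^2)e^{-s}$ on $\T$. The right side increases with $s$, since $RR'>R^2+1$. Thus $|h|^2\le1+R(0)^2=K(\delta)^2$. The asymptotic formula follows from $\cosh\tau\sim e\delta^{-2}$ and $\tau\sim2|\log\delta|$.
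\end{proof}

For $m=2$ put $J=g_2\partial g_1-g_1\partial g_2$. Recall Wolff's reduction: in any dimension, the map
\begin{equation}\label{eq:wolff}
h=f\bar g/|g|^2+u\,(-g_2,g_1)
\end{equation}
satisfies $g\cdot h=f$, and it is holomorphic exactly when $\dbar u=f\bar J/|g|^4$.

\begin{corollary}\label{co:eta}
Let $\Sigma$ be as in \eqref{eq:carl}, let $g:\Sigma\to\C^2$ be holomorphic with $\delta\le|g|\le1$, and let $\delta\le1/e$. There is a smooth solution of $\dbar\eta=\bar J/|g|^4$ on $\Sigma$ such that
$$
|\eta|\lesssim K(\delta),\qquad\int_\Sigma d_\Sigma|f|^2|\partial\eta|^2\lesssim K(\delta)^2\|f\|^2_{H^2(\Sigma)}\quad(f\in H^2(\Sigma)).
$$
\end{corollary}

\begin{proof}
The equation is conformally invariant. For the first estimate we may therefore assume that $\Sigma=\D$ and, by normal families, that $g$ is as in the preceding proof. Write the solution found there as $h=\bar g/|g|^2+\eta(-g_2,g_1)$. On $\T$ we have $|\eta|\le R(s)e^{-s}\le R(0)$, because $R'>R$. By \eqref{eq:psi},
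$$
|\Delta\eta|\le8|g'|^2/|g|^4\le8\delta^{-2}\Delta\psi_g .
$$
So the bounded function $|\eta|+8\delta^{-2}\psi_g$ is subharmonic, which gives the first estimate. The function $\psi=|\eta|^2+16\delta^{-2}\|\eta\|_\infty\psi_g$ then satisfies $\Delta\psi\ge|\partial\eta|^2$ and $\osc(\psi)\lesssim K(\delta)^2$. Now apply \eqref{eq:carl}.
\end{proof}

\section{The case of two generators}

\subsection{The $\dbar$-equation in $W^{1/2}$}
For smooth domains, Sobolev estimates for $\dbar$ are due to Kohn \cite{Kohn}. We need one on Lipschitz domains.

\begin{proposition}\label{pr:sob}
Let $\Omega$ be a bounded pseudoconvex domain with Lipschitz boundary. For every $\dbar$-closed $(0,1)$-form $v\in W^{1/2}(\Omega)$ there is $w$ with $\dbar w=v$ and $\|w\|_{W^{1/2}}\lesssim\|v\|_{W^{1/2}}$.
\end{proposition}

\begin{proof}
Choose a finite smooth partition of unity $\{\chi_\alpha\}$ near $\overline\Omega$ and open truncated convex cones $\mathcal C_\alpha$ with vertex $0$, such that $z+\mathcal C_\alpha\subset\Omega$ for all $z\in\Omega$ near $\operatorname{supp}\chi_\alpha$. Choose $\phi_\alpha\in C_0^\infty(\mathcal C_\alpha)$ with integral $1$ and vanishing first moments. Define
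$$
S_\varepsilon w(z)=\sum_\alpha\chi_\alpha(z)\int w(z+\varepsilon y)\phi_\alpha(y)\,dy .
$$
Let $E_\varepsilon$ be the same operator with $\dbar\chi_\alpha$ in place of $\chi_\alpha$, so that $\dbar S_\varepsilon w=S_\varepsilon\dbar w+E_\varepsilon w$.

Let $\|\cdot\|_t$ be the norm of $L^2(\Omega,e^{-t|z|^2})$, where $t\ge1$. For $\varepsilon\le1/t$, the translations above change the weight by a bounded factor. Differentiating the kernel and using Taylor's formula, we get
\begin{equation}\label{eq:smooth}
\|\nabla^jS_\varepsilon w\|_t+\|\nabla^jE_\varepsilon w\|_t\le C\varepsilon^{-j}\|w\|_t\quad(j\le2),\qquad\|w-S_\varepsilon w\|_t\le C\varepsilon^2\|\nabla^2w\|_t,
\end{equation}
with $C$ independent of $t$ and $\varepsilon$.

Let $A>1$ and $\varepsilon_k=A^{-k}/t$, and write $S_k,E_k$ for the corresponding operators. Start from $v_0=v$. Given the closed form $v_k$, H\"ormander's theorem \cite{Hor} provides $w_k$ with $\dbar w_k=v_k$ and $\|w_k\|_t\le t^{-1/2}\|v_k\|_t$. Set $v_{k+1}=v_k-\dbar S_kw_k$. Then
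$$
v_{k+1}=(I-S_k)v_k-E_kw_k,\qquad v_k=v-\sum_{j<k}(S_jv_j+E_jw_j).
$$
Insert the second identity into the first and use \eqref{eq:smooth}. The numbers $x_k=\varepsilon_k^{-1/2}\|v_k\|_t$ and $y_k=\varepsilon_k^{-1/2}\|v-S_kv\|_t$ then satisfy
$$
x_{k+1}\le A^{1/2}\Big(y_k+C'\sum_{j<k}A^{-3(k-j)/2}x_j+C't^{-1/2}x_k\Big),
$$
with $C'$ independent of $A$ and $t$. Fix first $A$ and then $t$ so large that the coefficients of the $x_j$ on the right sum to at most $1/2$. Young's inequality gives $\|x\|_{\ell^2}\lesssim x_0+\|y\|_{\ell^2}$.

Recall that $W^{1/2}$ is the real interpolation space $(L^2,W^2)_{1/4,2}$. By \eqref{eq:smooth}, the $K$-method \cite[Chapter 3]{BL} gives $\|y\|_{\ell^2}\lesssim\|v\|_{W^{1/2}}$. The $J$-method shows that $w=\sum S_kw_k$ satisfies $\|w\|_{W^{1/2}}\lesssim\|x\|_{\ell^2}$. Finally, $\dbar w=v$ because $v_k\to0$ in $L^2$.
\end{proof}

\subsection{Proof of Theorem \ref{th:two}(1)}
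Let $\|f\|_{H^2}=1$, $K=K(\delta)\asymp\delta^{-2}|\log\delta|$, and $v=f\bar J/|g|^4$. By \eqref{eq:wolff} and \eqref{eq:norms}, it suffices to solve $\dbar u=v$ with $\|u\|_*\lesssim K$.

The function $\varphi=|z|^2+|\log\delta|^{-1}\log|g|^2$ is bounded independently of $\delta$. It satisfies $i\partial\dbar\varphi\ge|\log\delta|^{-1}|g|^{-4}\,iJ\wedge\bar J$. Let $D\subset\Omega$ be pseudoconvex, $\psi$ psh on $D$, and $k\bar J$ a $\dbar$-closed form. H\"ormander's theorem with the weight $\varphi+\psi$ (see \cite[Chapter VIII]{Dem}) solves $\dbar u=k\bar J$ with
\begin{equation}\label{eq:hor}
\int_D|u|^2e^{-\psi}\lesssim|\log\delta|\int_D|k|^2|g|^4e^{-\psi}.
\end{equation}
In particular, there is $u_0$ on $\Omega$ with $\dbar u_0=v$ and $\|u_0\|_{L^2}\lesssim K$.

\emph{Step 1: local solutions.} Take unitary coordinates $(z',z_n=x+iy)$ centered at a boundary point, and a box $U=\{|z'|<r,\ |x|<r,\ |y|<r'\}$. We arrange that in $2U$ the domain is $\{y>\phi(z',x)\}$, with $\phi$ Lipschitz and $|\phi|<r'/2$. Put $D=\Omega\cap U$ and $V=U\cap\{|z'|<r/2\}$.

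The slices $\Sigma=\Sigma_{z'}$ of $D$ are simply connected and uniformly Lipschitz. They all contain a neighborhood of a fixed closed disc $\Sigma_0$ with center $a=3ir'/4$. We have $d_D\le d_\Sigma\lesssim d$ on $D$, and $d_\Sigma\lesssim d_D$ on $\Omega\cap V$. By \eqref{eq:norms} on the slices and on $\Omega$,
\begin{equation}\label{eq:slices}
\int_{|z'|<r}\|f(z',\cdot)\|^2_{H^2(\Sigma)}\lesssim1 .
\end{equation}

The form $\partial_nv=\partial_n(f|g|^{-4})\bar J$ is closed, where $\partial_n=\partial/\partial z_n$. By Oka's lemma we may apply \eqref{eq:hor} with $\psi=-\log d_D$. This gives $u'$ with $\dbar u'=\partial_nv$ and
\begin{equation}\label{eq:uprime}
\int_Dd_D|u'|^2\lesssim|\log\delta|\int_Dd_\Sigma\Big(\delta^{-4}|\partial_nf|^2+\delta^{-2}|f|^2\frac{|\partial_ng|^2}{|g|^4}\Big)\lesssim K^2 .
\end{equation}
The last step uses \eqref{eq:carl} and \eqref{eq:psi} on each slice, and then \eqref{eq:slices}.

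The function $H=\partial_nu_0-u'$ is holomorphic on $D$. Testing it against radial cut-off functions shows that it is $O(K)$ on each compact subset. Set
$$
u_V(z)=u_0(z)-\int_a^{z_n}H(z',\zeta)\,d\zeta .
$$
Then $\dbar u_V=v$ and $\partial_nu_V=u'$. The $L^2$ norm of $u_V$ on $\{|z'|<r/2\}\times\Sigma_0$ is $O(K)$.

Fix $z'$ and take $\eta$ from Corollary \ref{co:eta} on $\Sigma$. The function $u_V-f\eta$ is holomorphic on $\Sigma$, with derivative $u'-\eta\,\partial_nf-f\,\partial_n\eta$. By \eqref{eq:norms} on $\Sigma$,
$$
\sup_{t>0}\frac1t\int_{\{d_\Sigma<t\}}|u_V|^2\lesssim\int_\Sigma d_\Sigma|u'|^2+\int_{\Sigma_0}|u_V|^2+K^2\|f(z',\cdot)\|^2_{H^2(\Sigma)} .
$$
Integrating over $|z'|<r/2$ and using \eqref{eq:slices} and \eqref{eq:uprime}, we obtain $\|1_Vu_V\|_*\lesssim K$.

\emph{Step 2: patching.} Cover $\overline\Omega$ by finitely many such sets $V_\alpha$, with solutions $u_\alpha$, and by one set $V_0\Subset\Omega$, with the solution $u_0$. Let $\{\chi_\alpha\}$ be a subordinate partition of unity. Then $\tilde u=\sum\chi_\alpha u_\alpha$ satisfies $\|\tilde u\|_*\lesssim K$ and
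$$
\dbar\tilde u-v=\theta:=\sum_{\alpha,\beta}(u_\alpha-u_\beta)\,\chi_\beta\,\dbar\chi_\alpha .
$$
The differences $u_\alpha-u_\beta$ are holomorphic, so $\|\Delta\theta\|_{W^{-1}}\lesssim K$. By \eqref{eq:norms2}, $\|\theta\|_{W^{1/2}}\lesssim K$.

Proposition \ref{pr:sob} gives $w$ with $\dbar w=\theta$ and $\|w\|_{W^{1/2}}\lesssim K$. Since $\|\Delta w\|_{W^{-1}}\lesssim\|\theta\|_{L^2}$, we get $\|w\|_*\lesssim K$ from \eqref{eq:norms2}. The function $u=\tilde u-w$ is the required solution. \qed

\subsection{Proof of Theorem \ref{th:two}(2)}
We first find a holomorphic $I:\Omega\to\D$ whose boundary values are unimodular on a set of positive measure. Choose the origin so that $|z|$ attains its maximum over $\overline\Omega$ at a single point $p$. The boundary is strongly convex near $p$. So near the ray through $p$, the support function $s_0(\xi)$ of $\overline\Omega$ is $C^2$, with Hessian positive definite on $\xi^\perp$.

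Let $\beta$ be a smooth probability density supported in $(|p|-2\varepsilon,|p|-\varepsilon)$, with $\varepsilon$ small. Then $\int\max\{s_0(\xi),t|\xi|\}\beta(t)\,dt$ has these two properties at every $\xi\ne0$. It is therefore the support function of a strongly convex $C^2$ domain $\Omega'\supset\Omega$ whose boundary agrees with $\partial\Omega$ near $p$ (see \cite[\S2.5]{Sch}). Every strongly pseudoconvex $C^2$ domain carries a nonconstant inner function \cite{Alek,Low}. We let $I$ be the restriction of one on $\Omega'$, and put $E=\{z\in\partial\Omega:|I(z)|=1\}$.

Assume that $M=C_{\Omega,2}(\delta)<\infty$. Let $g$ be a disc in $X_\delta$, $F$ a polynomial and $N\in\mathbb N$. For each $j$, solve
$$
g(I^j)\cdot h_j=f_j:=I^NF(I^j),\qquad\|h_j\|_{H^2}\le M\|f_j\|_{H^2}.
$$
If $\{k_j\}$ is bounded in $H^2(\Omega)$, then $I^jk_j\to0$ locally uniformly, hence weakly in $L^2(\partial\Omega)$. In particular, as $j\to\infty$ the functions $I^{jk}$, $k\in\mathbb Z$, become orthonormal for the normalized surface measure $d\sigma/\sigma(E)$ on $E$. Along a subsequence, the limits
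$$
c_k=\lim_{j}\frac1{\sigma(E)}\int_Eh_j\,\bar I^{\,N+jk}\,d\sigma
$$
exist for all $k$, and they vanish for $k<0$. Comparing Taylor coefficients shows that $H=\sum c_k\zeta^k$ solves $g\cdot H=F$. By Bessel's inequality,
$$
\sum_k|c_k|^2\le M^2\lim_j\frac{\|f_j\|^2_{H^2}}{\sigma(E)}=M^2\Big(\int_\T|F|^2+\frac{|F(0)|^2}{\sigma(E)}\int_{\partial\Omega\setminus E}|I|^{2N}d\sigma\Big).
$$
The last term tends to $0$ as $N\to\infty$. Theorem \ref{th:Toep} and Proposition \ref{pr:lower} give $M\ge K(\delta)$. \qed

\section{The general case}

We now prove Theorem \ref{th:main}. For $n=1$ it follows from Theorem \ref{th:disc}, so let $n\ge2$. Adding zero generators, we may assume that $m=l+2$ with $0\le l\le n-1$. Then $q=l+1$. Constants in this section depend only on $n$ and on the domain constructed below.

\subsection{A lower bound on the disc}

\begin{lemma}\label{lm:Q}
Let $Q$ be a monic polynomial of degree $k\ge1$ with all zeros in $\{|y|\le1/2\}$, and put $Q_\delta(y)=\delta^kQ(y/\delta)$. Suppose that for every disc $(B,G)$ in $X_\delta$ there is $h\in H^\infty(\D)^2$ with $Bh_1+Q_\delta(G)h_2=1$ and $|h|\le M$. If $\delta\le1/64$, then $M\ge c_Q\,\delta^{-1-k}|\log\delta|$.
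\end{lemma}

\begin{proof}
Apply Lemma \ref{lm:env} with $\gamma(x)=(x_1,Q_\delta(x_2))$. Put $\xi_1=(0,1/\gamma_1)$ and $\xi_2=(-1/\gamma_2,0)$. The functions $p_j^\pm(x)=\B(x,\pm\xi_j(x))$ are psh on $\{\gamma_j\ne0\}$. We have $\xi_1-\xi_2=\gamma/(\gamma_1\gamma_2)$, so \eqref{eq:sym} gives
\begin{equation}\label{eq:cocycle}
p_1^\pm-p_2^\pm=\pm\re\frac1{\gamma_1\gamma_2}.
\end{equation}
Thus $p=p_j^++p_j^-$ is a globally defined psh function on $X_\delta$. Likewise $T=i\partial\dbar p_j^+$ is a globally defined current, and $0\le T\le i\partial\dbar p$. We bound the mass of $T$ near $|x|\asymp\delta$ from above and from below.

From $\B\le\Phi$ we get $p\le2M/|\gamma|$. The function $\lambda\mapsto\B(x,\lambda\xi)$ on $\C$ is subharmonic and positively homogeneous of degree one, hence convex. So $p\ge0$.

Let $\mu(r)$ be the mean of $p$ over $\{|x|=r\}$. Since $\mu(|x|)$ is psh on a shell in $\C^2$, the function $\mu$ is convex and nondecreasing in $\log r$. Also $\mu\ge0$ and $\mu(1/2)\lesssim M$. Therefore $r\mu'(r)\lesssim M/|\log\delta|$ at $r=4\delta$. In the coordinates $y=x/\delta$, Green's formula now bounds the mass of $\Delta p$ on $S=\{2\le|y|\le3\}$. We obtain
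\begin{equation}\label{eq:mass}
\text{the mass of $T$ on $S$ is }\lesssim M/|\log\delta| .
\end{equation}

In these coordinates $1/(\gamma_1\gamma_2)=\delta^{-1-k}\kappa$, where $\kappa=1/(y_1Q(y_2))$. Write $Q=Q(y_2)$, and set
$$
\theta=\frac{|y_1|^2}{|y_1|^2+|Q|^2},\qquad\alpha=\kappa\,\dbar\theta=\frac{\bar Q\,d\bar y_1-\bar y_1\,d\bar Q}{(|y_1|^2+|Q|^2)^2}.
$$
The form $\alpha$ is smooth and $\dbar$-closed on $\{|y|>1\}$. By \eqref{eq:cocycle},
$$
v=p_2^++\delta^{-1-k}\re(\theta\kappa)=p_1^+-\delta^{-1-k}\re((1-\theta)\kappa)
$$
is globally defined, and
$$
-iT=\partial\dbar v-\tfrac12\delta^{-1-k}(\partial\alpha-\dbar\bar\alpha).
$$
Let $\chi$ be smooth, equal to $1$ for $|y|\le2$ and to $0$ for $|y|\ge3$. Put $\omega=y_1y_2^{k-1}dy_2$. The test form $\Psi=\dbar\chi\wedge\omega$ is $\dbar$-closed and supported in $S$, so it annihilates $\partial\dbar v$ and $\dbar\bar\alpha$. By bidegree and Stokes' theorem,
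$$
\int\partial\alpha\wedge\Psi=\int d\alpha\wedge d\chi\wedge\omega=\pm\int_{|y|=2}\alpha\wedge d\omega=\pm4\pi^2\sum\operatorname{Res}\frac{y^{k-1}}{Q(y)}=\pm4\pi^2 .
$$
The third equality is the Bochner--Martinelli form of the residue theorem \cite[Chapter 5, \S1]{GH}. Hence $|\int T\wedge\Psi|=2\pi^2\delta^{-1-k}$. Comparison with \eqref{eq:mass} proves the lemma.
\end{proof}

\subsection{A perforated square}
Let $\wp$ be the Weierstrass function of the lattice $\mathbb Z+i\mathbb Z$. Its derivative has simple zeros at the three half periods. There $\wp$ takes the values $e_1,0,-e_1$, with $e_1>0$, and $\wp''=6\wp^2-2e_1^2$ takes the values $4e_1^2,-2e_1^2,4e_1^2$.

Let $\delta=8^{-j}$ with $j\ge4$. Put $r=\delta^{1/3}$ and $N=\delta^{-2}$. Let $D=D_j$ be the square $\{1/8<\re z,\im z<N+3/8\}$ with the closed discs of radius $r$ about its $N^2$ lattice points removed. Then $|\wp'|\lesssim1/\delta$ on $\overline D$. For $F\in\mathcal O(D)$ define
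$$
\Lambda F=\frac{4e_1^2}{N^2}\sum_{z\in D,\ \wp'(z)=0}\frac{F(z)}{\wp''(z)} .
$$
Each half period is represented $N^2$ times in $D$. So for any function $\phi$,
\begin{equation}\label{eq:diff}
\Lambda(\phi\circ\wp)=\phi(e_1)-2\phi(0)+\phi(-e_1).
\end{equation}
Although $\Lambda$ is an average of point values, cancellation makes its norm small.

\begin{lemma}\label{lm:Lambda}
$|\Lambda F|\lesssim\delta\,\big(|D|^{-1}\int_D|F|^2\big)^{1/2}$.
\end{lemma}

\begin{proof}
By the residue theorem, $N^2\Lambda F$ is a constant multiple of $\oint F\,dz/\wp'$. The contour consists of the boundary of the square $[1/4,N+1/4]^2$ and the circles of radius $2r$ about the lattice points.

On the first part $|\wp'|\gtrsim1$, and the submean inequality bounds its contribution by a multiple of $\sqrt N\|F\|_{L^2(D)}$. On each circle $|\wp'|\gtrsim1/\delta$, so the contribution is at most a multiple of $\delta$ times the $L^2$ norm of $F$ on the annulus with radii $r$ and $3r$. By the Cauchy--Schwarz inequality, the circles together contribute $\lesssim\delta N\|F\|_{L^2(D)}$. Since $\sqrt N=\delta N$ and $|D|\asymp N^2$, the lemma follows.
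\end{proof}

On $\overline D^{\,l}$ we set
$$
\Gamma=\delta\big(\wp'(z_1),\dots,\wp'(z_l)\big),\qquad P=\epsilon\delta\sum_{k=1}^l\wp(z_k).
$$
Because $|\wp|\lesssim1+|\wp'|$, we can fix $\epsilon=\epsilon(n)>0$ so that $n\epsilon e_1\le1/2$ and
\begin{equation}\label{eq:P}
|P|\le\tfrac13(|\Gamma|+\delta),\qquad|\Gamma|\lesssim1 .
\end{equation}

\subsection{Construction of the domain}
Choose disjoint closed intervals $J_j\subset(0,1/2)$, $j\ge4$, converging to $0$. Choose a smooth convex function $\phi$ on $\mathbb R$ such that $\phi''$ vanishes exactly on $\{0\}\cup\bigcup J_j$. Put $u_0(z)=\phi(\re z)+\phi(\im z)$.

For each $j$ there is a complex affine function $a_j$ such that $u_0=\re a_j$ on the square $S_j=J_j+iJ_j$ and $u_0>\re a_j$ elsewhere. There are pairwise disjoint open squares $S_j'\supset S_j$ with $\Delta u_0>0$ on $S_j'\setminus S_j$. By a complex affine map we identify $D_j$ with a perforated copy of the interior of $S_j$.

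Let $\pi_j$ be a polynomial whose zeros are simple and are the centers of the holes. Convolve $\log|\pi_j|$ with a radial kernel that is positive exactly on an open disc of the same radius as the holes. The result $v_j$ is smooth and subharmonic. It exceeds $\log|\pi_j|$ in the open holes and equals $\log|\pi_j|$ elsewhere. Multiplying $\pi_j$ by a constant, we may assume that $v_j\ge0$. Take $\chi_j\in C_0^\infty(S_j')$ with $0\le\chi_j\le1$ and $\chi_j=1$ near $S_j$, and set
$$
u=u_0+\sum_j\chi_jv_j/\nu_j .
$$
We choose the integers $\nu_j$ so large that $u$ is smooth and subharmonic, and that $\nu_j(u_0-\re a_j)>v_j$ on $\{\chi_j<1,\ |z|^2\le n+1\}$. Then
\begin{equation}\label{eq:touch}
\log|\pi_j|\le\nu_j(u-\re a_j)\ \text{ on }\{|z|^2\le n+1\},\quad\text{with equality exactly on }\overline D_j .
\end{equation}

Let $\vartheta$ be a smooth convex function with $\vartheta=0$ on $(-\infty,n]$ and $\vartheta(n+1)=1$. Define
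$$
\Omega=\Big\{(w,z)\in\C\times\C^{n-1}:\ |w|^2e^{2\sum_ku(z_k)}+\vartheta(|z|^2)<1\Big\}.
$$
This is a bounded domain with a smooth psh defining function. In the coordinates $(\arg w,z)$, the surface measure of $\partial\Omega$ has a bounded density, which is also bounded below over $\{|z|^2\le n\}$.

Fix $j$, and write $\delta=8^{-j}$, $D=D_j$, $\nu=\nu_j$ and $Z=\overline D^{\,n-1}$. By \eqref{eq:touch}, the entire function
$$
I(w,z)=w^\nu\prod_{k=1}^{n-1}e^{\nu a_j(z_k)}\pi_j(z_k)
$$
satisfies $|I|\le1$ on $\overline\Omega$. Equality holds exactly at the boundary points lying over $Z$. This lets us transfer solutions from $\Omega$ to $\D\times D^l$.

\begin{lemma}\label{lm:transfer}
There is $c_0>0$, depending only on $n$, with the following property. Put $C_*=C_{\Omega,l+2}(c_0\delta)$. For every disc $(B,G)$ in $X_\delta$ and every polynomial $F$, there is a holomorphic map $h=(h_1,h',h_m):\D\times D^l\to\C\times\C^l\times\C$ with
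\begin{equation}\label{eq:product}
B(\zeta)h_1+\Gamma(z)\cdot h'+\big(G(\zeta)+P(z)\big)h_m=F(\zeta)
\end{equation}
and
$$
|D|^{-l}\int_{D^l}\|h(\cdot,z)\|^2_{H^2(\D)}\lesssim C_*^2\|F\|^2_{H^2(\D)} .
$$
\end{lemma}

\begin{proof}
By Runge's theorem, approximate $\wp$ and $\wp'$ uniformly on $\overline D$ by rational functions whose finite poles are centers of holes. Let $\tilde\Gamma,\tilde P$ be the resulting approximations of $\Gamma,P$. By \eqref{eq:P}, we have $|\tilde P|\le\frac12(|\tilde\Gamma|+\delta)$ and $|\tilde\Gamma|\lesssim1$ on a neighborhood $V$ of $Z$.

The functions $I^\mu\tilde\Gamma$ and $I^\mu\tilde P$ are entire for large $\mu$. As $\mu\to\infty$ they tend to $0$ uniformly on $\overline\Omega\cap\{z\notin V\}$. So we can fix $\mu$ with
$$
|I^\mu\tilde P|\le\tfrac12(|I^\mu\tilde\Gamma|+\delta),\qquad|I^\mu\tilde\Gamma|\lesssim1\qquad\text{on }\Omega .
$$
For $0<t<1$ put $\zeta=(I-t)/(1-tI)$, and define on $\Omega$
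$$
g=\big(B(\zeta),\ I^\mu\tilde\Gamma,\ G(\zeta)+I^\mu\tilde P\big),\qquad f=F(\zeta)\frac{\sqrt{1-t^2}}{1-tI}.
$$
We have $\delta\le|(B,G)|\le\frac32|g|+\frac12\delta$. Hence $\delta/3\le|g|\le C_0$ for some $C_0=C_0(n)\ge1$. With $c_0=1/(3C_0)$, there is a solution of $g\cdot h=f$ with $\|h\|_{H^2}\le C_*\|f\|_{H^2}$.

The mean of $|f|^2$ over the boundary circle above $z$ is at most $\int_\T|F|^2$. If $z\notin Z$, this mean tends to $0$ as $t\to1$. Therefore
$$
\limsup_{t\to1}\|f\|^2_{H^2(\Omega)}\lesssim|D|^{n-1}\|F\|^2_{H^2(\D)} .
$$

The data $g$ and $f$ are invariant under $w\mapsto e^{2\pi i/\nu}w$. By averaging, we may assume that $h$ is invariant too. Over $D^{n-1}$ it is then a holomorphic function of $(I,z)\in\D\times D^{n-1}$. Regard
$$
h_t=h\,(1-tI)/\sqrt{1-t^2}
$$
as a function of $(\zeta,z)\in\D\times D^{n-1}$. It solves $g\cdot h_t=F(\zeta)$. This change of variable is an isometry of $H^2(\D)$, so
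$$
\int_{D^{n-1}}\|h_t(\cdot,z)\|^2_{H^2(\D)}\lesssim\|h\|^2_{H^2(\Omega)} .
$$
As $t\to1$, we have $I=(\zeta+t)/(1+t\zeta)\to1$ locally uniformly in $\zeta$. Take a normal limit, first as $t\to1$ and then as $(\tilde\Gamma,\tilde P)\to(\Gamma,P)$. The limit solves \eqref{eq:product}. Averaging it over $z_{l+1},\dots,z_{n-1}$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Let $Q(y)=\prod_{i=-l}^l(y+i\epsilon e_1)$. It has degree $k=2l+1$, and its zeros lie in $\{|y|\le1/2\}$. At every zero of $\Gamma$ we have $Q_\delta(-P)=0$.

Let $\Lambda_l$ be the functional obtained by applying $\Lambda$ in each of the variables $z_1,\dots,z_l$. It annihilates all multiples of the components of $\Gamma$ and of $Q_\delta(-P)$. By Lemma \ref{lm:Lambda}, its norm with respect to the normalized measure on $D^l$ is $\lesssim\delta^l$.

Take $(B,G)$, $F$ and $h$ as in Lemma \ref{lm:transfer}. The function
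$$
E=\frac{Q_\delta(G)-Q_\delta(-P)}{G+P}
$$
is a polynomial in $G$, $P$ and $\delta$, so $|E|\lesssim1$. At the zeros of $\Gamma$ it equals $Q_\delta(G)/(G+P)$. By \eqref{eq:diff}, $\Lambda_l\big(1/(y+P)\big)$ is the central difference of order $2l$ of the function $1/y$, with step $\epsilon e_1\delta$. This difference equals $(2l)!\,(\epsilon e_1\delta)^{2l}/Q_\delta(y)$. Hence $\Lambda_lE=(2l)!\,(\epsilon e_1\delta)^{2l}$.

Multiplying \eqref{eq:product} by $E$ and applying $\Lambda_l$, we get
$$
B\,\Lambda_l(Eh_1)+Q_\delta(G)\,\Lambda_l(h_m)=(2l)!\,(\epsilon e_1\delta)^{2l}F .
$$
So the equation $BH_1+Q_\delta(G)H_2=F$ has a solution with $\|H\|_{H^2}\lesssim\delta^{-l}C_*\|F\|_{H^2}$. By Theorem \ref{th:Toep}, the hypothesis of Lemma \ref{lm:Q} holds with $M\lesssim\delta^{-l}C_*$. That lemma gives $\delta^{-l}C_*\gtrsim\delta^{-2l-2}|\log\delta|$. Since $q=l+1$, this means that
$$
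C_{\Omega,m}(c_0\delta)\gtrsim\delta^{-1-q}|\log\delta|\qquad\text{for }\delta=8^{-j},\ j\ge4 .
$$
The function $C_{\Omega,m}$ is nonincreasing and at least $1$, so the theorem follows for all $\delta\le1/e$. \qed

\end{document}
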